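\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\title{Hecke orbits and divisors on integral models of compact Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}

\newcommand{\Af}{\mathbb{A}^\infty}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\bar{\mathbb{Q}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fri}{\mathfrak{i}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fX}{\mathfrak{X}}
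\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\cay}{\operatorname{cay}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\Tr}{\operatorname{Tr}}
\usepackage{hyperref}

\begin{document}

\begin{abstract}
Let $X$ be a compact Shimura variety of abelian type whose adjoint group is $\Q$-simple of type $A_1$, $B_n$, $C_n$ or $D_{2n}$. We prove that the Hecke orbit of an arbitrary algebraic point of $X$ meets an arbitrary divisor modulo infinitely many primes.

More precisely, we show that along a suitable sequence of Hecke operators any given finite set of places accounts for an arbitrarily small part of the arithmetic intersection number. Theorems of this kind are due to Charles for modular curves and to Shankar, Shankar, Tang and Tayou for special divisors. Our divisors need not be special, and no Borcherds products are used.
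\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Kisin's integral canonical models \cite{kis}, and the models over $\cO_E[1/N]$ which Lovering \cite{lov} constructs for Shimura varieties of abelian type and their automorphic vector bundles, allow one to speak of the primes dividing a value of an automorphic form. This matters most when the Shimura variety is compact, so that there are no $q$-expansions to fall back on. A basic question is then which primes occur when a fixed form is evaluated along an isogeny class. Geometrically, one asks for the primes modulo which a given point becomes isogenous to a point of a given divisor.

One expects infinitely many, in analogy with Ih's conjecture on integral torsion points \cite{bir}. For the modular curve this is Charles' theorem \cite{cha} that two elliptic curves over a number field have geometrically isogenous reductions infinitely often, and it is closely related to the results on singular units in \cite{hab-units} and \cite{hmr}. In higher dimension, Shankar and Tang \cite{st} and Shankar, Shankar, Tang and Tayou \cite{sstt} showed that a point of a Hilbert modular surface, or of an orthogonal Shimura variety over $\Q$ with potentially good reduction everywhere, meets special divisors modulo infinitely many primes. They deduced that the Picard rank of a K3 surface with such reduction jumps infinitely often. Those proofs depend on the divisors being special: the global height is computed with Borcherds products, and the local intersections by counting vectors in quadratic lattices. Neither tool is available for the divisor of a general automorphic form. Heuristics for the corresponding problem over a single finite field are given in \cite{sts}.

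In this paper we treat arbitrary divisors on a large class of compact Shimura varieties.

To state the result, let $(G,\fX)$ be a Shimura datum of abelian type and $X=\Gamma\backslash\fX^+$ a geometrically connected component of its Shimura variety at a neat level, defined over a number field $L$. Let $\cS/\cO_L[1/N]$ be the model obtained from the integral canonical model.\footnote{Any two models agree away from finitely many primes, so the choice does not affect the truth of the theorem.} The \emph{Hecke orbit} of the image of $z\in\fX^+$ is the set of images of the points $\gamma z$ with $\gamma\in G^{der}(\Q)_+$.

\begin{thm*}
Suppose $G^{ad}$ is $\Q$-simple, anisotropic, and of type $A_1$, $B_n$, $C_n$ or $D_{2n}$. Let $x\in X(\Qbar)$ be any point and $Z\subset X_{\Qbar}$ any nonzero effective divisor. Then there are infinitely many primes $p$ such that, at some place above $p$, a point of the Hecke orbit of $x$ reduces to a point of the closure of $Z$ in $\cS$.
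\end{thm*}

Thus if an integral section of an automorphic line bundle has a zero, infinitely many primes divide its values on any one Hecke orbit. The theorem covers all compact quaternionic Shimura varieties of positive dimension and the compact inner forms of Hilbert--Siegel varieties. It also covers the compact orthogonal Shimura varieties of signature $(n,2)$ over totally real fields when $n\geq 3$ and $4\nmid n$.

We deduce it from a quantitative statement, which we give here for data of Hodge type. Write $h$ for the Faltings height and $\lambda_v(\cdot,Z)$ for the local Weil function of $Z$ at a place $v$. For a prime $\ell$ at which $G^{ad}$ splits we define a Hecke operator $T_{t_\ell}$ in (\ref{translates}).

\begin{thm*}
Keep the hypotheses above, with $(G,\fX)$ of Hodge type and $x,Z$ defined over $L$. Let $S$ be a finite set of places of $L$. There is a finite union $Y$ of proper special subvarieties with the following property. For every $\epsilon>0$ there are a Hecke operator $T_a$ and infinitely many primes $\ell$ such that, on the points of $T_aT_{t_\ell}x$ outside $Y\cup Z$, the mean of $h$ is at least $\frac13\log\ell$, while the mean of $\lambda_v(\cdot,Z)$ is at most $\epsilon\log\ell$ for every $v\in S$.
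\end{thm*}

Let us describe the proof. The comparison of a growing height with local terms is the strategy of \cite{bir}, \cite{hab-units} and \cite{cha}. Its difficulty is that equidistribution does not prevent a single translate from lying so close to $Z$ that it carries the whole height. We exclude this in two quite different ways, according to the place.

At a finite place where no power of Frobenius is central, we choose $a$ so that the local Galois orbit of \emph{every} translate contains a long piece of a unipotent Hecke orbit. A translate close to $Z$ is then close to many Hecke images of $Z$ at once, and this forces it close to a special subvariety. The principle of playing Galois against Hecke orbits is that of Edixhoven and Yafaev \cite{ey}, and the conclusion resembles the Tate--Voloch theorems for special points in \cite{hab-tv} and \cite{qiu}.

At the remaining places, including the archimedean ones, the translates are parametrised by rational points of an algebraic group. We count the rational points lying very near an analytic set, following an idea of Habegger \cite{hab-app} but working $p$-adically as well, and we use a quantitative form of the Ax--Lindemann theorem on the standard principal bundle. Again almost all translates close to $Z$ turn out to be close to a special subvariety.

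Closeness to a special subvariety means that some rational tensor is nearly a Hodge class at $x$. We show that all such tensors become Hodge simultaneously at a single nearby point, which lets us bound their effect using equidistribution over $\C$. We also show that at most scales none of them is extremely close to being Hodge, by a gap argument in the spirit of \cite{cha} and \cite{sstt}. At finite places the necessary rational structure comes from two recent preprints \cite{oai-hodge}, \cite{oai-rat}, reported on in \cite{mil26}. What we use from them is stated in (\ref{cycles}).

We have not been able to treat all Shimura varieties. The restriction on the Dynkin type is used only in (\ref{elliptic prime}), but it excludes the types $A_n$ with $n\geq2$ and $D_{2n+1}$. We also say nothing about noncompact or exceptional Shimura varieties, and we obtain no lower bound for the density of the primes in the first theorem.

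\section{Hecke orbits}

\subsection{Setup}

\subsubsection{}
From now on $(G,\fX)\hookrightarrow (GSp(V),S^\pm)$ is a datum of Hodge type with $G^{ad}$ $\Q$-simple and anisotropic. Fix a self-dual lattice $V_\Z$ and a neat level $K=\prod_qK_q$ stabilising $V_{\hat\Z}$. We take $K$ small enough that $\Sh_K(G,\fX)$ is a closed subvariety of a Siegel variety $\cA$ of neat level \cite[1.15]{del}. Let $X=\Gamma\backslash\fX^+$ be a geometrically connected component, a smooth projective variety over a number field $L$. Fix $x\in X(L)$ and a reduced closed subscheme $Z\subsetneq X$.

We write $A_y$ for the principally polarised abelian variety attached to $y\in\cA$. Since $G^{ad}$ is anisotropic, $A_y$ has potentially good reduction everywhere when $y\in X$, and the universal abelian scheme extends over a proper model of $X$ at each prime \cite{lee}, \cite{mp}. Enlarging $L$, we assume that $A_x$ has good reduction everywhere. Choose a lift $\tilde x$ of $x$ to infinite level, and define $\rho:\Gal(\Qbar/L)\to K$ by $\sigma(\tilde x)=\tilde x\rho(\sigma)$.

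\subsubsection{}\label{translates}
Let $G^{sc}$ be the simply connected cover of $G^{der}$, and $\cG\subset G(\Af)$ the group generated by $K$ and the image of $G^{sc}(\Af)$. For $g\in\cG$ the image $xg$ of $\tilde xg$ lies in $X$, and by strong approximation it belongs to the Hecke orbit of $x$. We call $xg$, together with the coset $gK$, a \emph{translate}. Its \emph{level} $\|g\|$ is the least positive integer $m$ with $mgV_{\hat\Z}\subset V_{\hat\Z}$. There is a quasi-isogeny from $A_x$ to $A_{xg}$ which respects the polarisations and has denominator dividing $\|g\|$, as does its inverse.

For any point $y$ of $X$, let $T_gy$ be the multiset of its translates indexed by $KgK/K$, and let $\deg g$ be its size. Proportions and means are always taken with multiplicities. The multiset $T_gx$ is Galois stable.

Away from a finite set of primes, $G$ has a reductive model acting on $V_\Z$ with $K_q=G(\Z_q)$. We call a prime $q$ outside this set \emph{split} if $G^{ad}$ splits over $\Q_q$. For such a prime let $t_q$ be the value at $q$ of the sum of the positive coroots of a split maximal torus of $G^{sc}_{\Z_q}$. Then $\deg t_q\geq q$ and $\|t_q\|\leq q^{c_0}$, with $c_0$ independent of $q$.

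\subsubsection{}
For a place $v$ of $L$, let $C_v$ be the completed algebraic closure of $L_v$, and fix an embedding $\Qbar\subset C_v$. A projective embedding of $\cA$ gives a distance $d_v$ on $\cA(C_v)$. For a reduced closed subscheme $W\subset X$, let $\lambda_v(\cdot,W)\geq0$ be a Weil function defined by equations for $W$ over $L$, so that it is invariant under $\Gal(\bar L_v/L_v)$. By the \L{}ojasiewicz inequality each of $\lambda_v(\cdot,W)$ and $-\log d_v(\cdot,W)$ is bounded by an affine function of the other.

Unless we say otherwise, constants may depend on $X$, $x$, $Z$, the place $v$ and the subvariety $Y$ introduced below. They never depend on the translate.

\subsection{Equidistribution}

\subsubsection{}\label{mixing}
We use the following form of the spectral gap \cite{cou}, \cite{clo}, \cite{gmo}. There is $\delta>0$ such that, for $g$ a product of powers of the $t_q$, the averaging operator $(\deg g)^{-1}T_g$ has norm $O((\deg g)^{-\delta})$ on the functions of mean zero in $L^2(\Gamma\backslash G^{ad}(\R)^+)$. In this subsection $g$ is always of this form.

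\begin{lem}\label{exact}
There is $\delta\in(0,1]$ such that for every closed subvariety $W\subsetneq X_\C$ and every $y\in X(\C)$, the proportion of $T_gy$ lying in $W$ is $O_W((\deg g)^{-\delta})$. The constant is independent of $y$, and also of $W$ when $W$ is a point.
\end{lem}
\begin{proof}
Let $\varpi$ be the proportion, $d=\dim X$, and $W_s$ the $s$-neighbourhood of $W$, which has volume $O(s)$. The branches of $T_g$ are local isometries, so the average of the indicator function of $W_s$ under $T_g$ is at least $\varpi$ on the ball of radius $s$ about $y$. By (\ref{mixing}) and the Cauchy--Schwarz inequality, $\varpi=O(s+s^{-d}(\deg g)^{-\delta})$. Take $s=(\deg g)^{-\delta/(d+1)}$ and rename $\delta$.
\end{proof}

We fix this $\delta$. The statement is algebraic, so it holds over each $C_v\cong\C$.

\begin{lem}\label{bounded}
For each $g$ and $v$ there is $R_g$ such that for all $y\in X(C_v)$, the proportion of $T_gy$ on which $\lambda_v(\cdot,Z)>R_g$ is $O_Z((\deg g)^{-\delta})$.
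\end{lem}
\begin{proof}
On a finite \'etale cover of $X$ the correspondence $T_g$ splits into $\deg g$ morphisms to $X$. By (\ref{exact}), any collection of more than the stated proportion of the pullbacks of $Z$ has empty intersection. The cover is projective, so the minimum of the corresponding Weil functions is bounded.
\end{proof}

\begin{lem}\label{ample}
If $Z$ is a nonzero effective divisor, then $T_gZ$ is ample when $\deg g$ is large.
\end{lem}
\begin{proof}
Write $\fX^+=\prod_\tau\fX_\tau$ as a product of irreducible domains, with dimensions $d_\tau$ and invariant K\"ahler forms $\omega_\tau$. Applying (\ref{mixing}) to harmonic forms, we see that $(\deg g)^{-1}[T_gZ]$ tends to the invariant part $\sum c_\tau\omega_\tau$ of $[Z]$. The coefficient $c_\tau$ is a positive multiple of
$$\int_Z\omega_\tau^{d_\tau-1}\wedge\prod_{\sigma\neq\tau}\omega_\sigma^{d_\sigma}.$$
The integrand is nonnegative, and it vanishes only where the tangent hyperplane of $Z$ contains the tangent space of $\fX_\tau$. So if $c_\tau=0$, the preimage of $Z$ in $\fX^+$ is stable under the corresponding simple factor of $G^{ad}(\R)^+$. That factor and $\Gamma$ have dense orbits on $\fX^+$, because $G^{ad}$ is $\Q$-simple, and this is absurd. Hence the limit is a K\"ahler class.
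\end{proof}

\subsection{Growth of the height}

The Faltings height $h$ is a Weil height on $X$ for the Hodge bundle. The next estimate is of the type found by Autissier \cite{aut} for Siegel varieties.

\begin{prop}\label{height}
We have $h(xg)=h(x)+O(\log\|g\|)$. For every large split prime $\ell$, the mean of $h$ on $T_{t_\ell}x$ is at least $\frac12\log\ell$.
\end{prop}
\begin{proof}
The first claim is Faltings' isogeny estimate \cite{fal}.

For the second, let $w\mid\ell$, and normalise $|\ell|_w=\ell^{-1}$. For an abelian scheme $A$ over $\cO=\cO_{C_w}$, the Hodge--Tate map $T_\ell A\otimes\cO\to\omega_{A^\vee}$ is functorial and its cokernel is killed by $\ell^{1/(\ell-1)}$ \cite{far}. For $A_x$ its top exterior power is a linear form $\xi$ on $\bigwedge^sV\otimes C_w$, where $2s=\dim V$. Scale it to have norm one.

Let $y=xkt_\ell$ with $k\in K_\ell$. The quasi-isogeny between $A_x$ and $A_y$ is an isometry on the determinant of the Hodge bundle at all places not above $\ell$. At $w$ it increases the degree by
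$$\log\|\xi\circ kt_\ell\|+O(\ell^{-1}\log\ell).$$
Since $T_{t_\ell}x$ is Galois stable, the mean of $h(y)-h(x)$ is a weighted mean over $w$ of the mean of this quantity over $k$.

We always have $\log\|\xi\circ kt_\ell\|=O(\log\ell)$. It is at least $\log\ell$ as soon as $\xi\circ k$ has norm one on a weight space of $\bigwedge^sV$ of negative weight for the cocharacter defining $t_\ell$. Now the Hodge--Tate filtration is a point of a flag variety of $G$ of positive dimension \cite{cs}. Its Pl\"ucker image spans a nontrivial representation of $G^{sc}$, on which our regular cocharacter has weights of both signs. So the components in question do not all vanish identically on the flag variety, and for large $\ell$ the same holds modulo $\ell$. The flag variety is homogeneous. Hence the exceptional $k$ reduce into a hypersurface of bounded degree in $G_{\bar\F_\ell}$, and their proportion is $O(1/\ell)$. The mean of $h(y)-h(x)$ is therefore at least $(1-O(1/\ell))\log\ell$.
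\end{proof}

\subsection{Reduction to a local statement}

The rest of the paper is devoted to the following theorem.

\begin{thm}\label{local}
Suppose $G^{ad}$ is of type $A_1$, $B_n$, $C_n$ or $D_{2n}$, and let $S$ be a finite set of places of $L$. There is a finite union $Y$ of proper special subvarieties of $X$, defined over $L$, such that for every $\epsilon>0$ there are a product $a$ of powers of the $t_q$ and infinitely many split primes $\ell$ with
$$\frac{1}{\deg(at_\ell)}\sum_{y\in T_{at_\ell}x,\ y\notin Y\cup Z}\lambda_v(y,Z)\leq\epsilon\log\ell\qquad\text{for all }v\in S.$$
\end{thm}

\subsubsection{}
Let us deduce the theorems of the introduction. By (\ref{exact}) the proportion of $T_{at_\ell}x$ in $Y\cup Z$ tends to zero with $1/\ell$, and $T_a$ changes heights by a bounded amount. So the second theorem follows from (\ref{local}) and (\ref{height}). Enlarging $L$ and shrinking $K$ do not affect it.

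For the first, a component of a Shimura variety of abelian type has a finite cover, over $\Qbar$, by a component of one of Hodge type with the same adjoint group. Pulling back $x$ and $Z$, we may work in the present setting. A Hecke correspondence spreads out over almost all primes, so by (\ref{ample}) we may also assume that $Z$ is the support of an ample divisor.

Suppose only finitely many primes occur. Let $S$ consist of the archimedean places and the places above these primes and above $N$. Then the local heights of all translates with respect to $Z$ vanish outside $S$. By ampleness, on any finite Galois stable multiset of translates the mean of $h$ is at most
$$C+C\sum_{v\in S}\big(\text{mean of }\lambda_v(\cdot,Z)\big),$$
with $C$ independent of the multiset. For small $\epsilon$ this contradicts the second theorem.

\section{Approximate Hodge classes}

In this section we fix a place $v$ and a finite union $Y$ of proper special subvarieties of $X$. If $v\mid p$ we consider only translates $xg$ with $g_p\in K_p$, and we put $k=\Q_p$. If $v$ is archimedean we put $k=\R$.

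\subsection{Period charts}

\subsubsection{}\label{charts}
For $y\in X(C_v)$ let $H_y$ be the first de Rham homology of $A_y$. We give it the Hodge norm if $v$ is archimedean, and the norm defined by the integral de Rham lattice if $v$ is finite.

Since $X$ is projective, there is a radius independent of $y$ such that the Gauss--Manin connection is trivial on the ball $B(y)\subset\cA(C_v)$ of that radius, with uniformly bounded parallel transport. By the Kodaira--Spencer isomorphism, after shrinking the radius the period map identifies $B(y)$ with a neighbourhood of the Hodge filtration in the Lagrangian Grassmannian of $H_y$. The period map and its inverse have uniformly bounded first and second derivatives. When $v$ is finite we may also assume that all points of $B(y)$ have the same polarised reduction. Parallel transport is then the identification of the fibres with the crystalline homology of this reduction \cite{bo}.

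\subsubsection{}\label{companions}
Write $z$ for the Hodge filtration of $H_x$. For a translate $y$, the quasi-isogeny induces a filtered isometry $\iota_y:H_x\to H_y$. In period charts the corresponding branch of the Hecke correspondence is given by $\iota_y$. At finite places this holds because isogenies of degree prime to $p$ deform uniquely.

We can therefore fix a small ball $B\subset X(C_v)$ about $x$ with the following property. If $x'\in B$ has period $z'$, then for every translate $y$ there is a point $y'\in B(y)$ with period $\iota_y(z')$, and $y\mapsto y'$ is a bijection from $T_gx$ to $T_gx'$ for every $g$. We call $y'$ the \emph{companion} of $y$ with respect to $x'$.

\subsection{Rational tensors}

The following theorem collects what we need about algebraic cycles. Parts (1) and (2) follow from the Hodge conjecture for CM abelian varieties \cite{oai-hodge} by theorems of Milne \cite{mil99}, \cite{mil02}, which give the full Tate conjecture and the Hodge standard conjecture; see \cite[\S3]{mil26}. Part (3) is proved in \cite{oai-rat}.

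\begin{thm}\label{cycles}
Let $\bar A$ be a polarised abelian variety over $\bar\F_p$, and $m\geq1$.
\begin{enumerate}
\item Numerical equivalence agrees with \'etale and with crystalline homological equivalence on the powers of $\bar A$. In particular the algebraic endomorphisms of the motive $h_1(\bar A)^{\otimes m}$ form a finite dimensional $\Q$-algebra $\Lambda_m$, which acts on each realisation with the same rational trace.
\item The quadratic form $\Tr(tt^\dagger)$ on $\Lambda_m$ is positive definite, where $\dagger$ is the adjoint for the polarisation.
\item If $\bar A$ is the reduction of an abelian variety $A/\Qbar$, then each Hodge class in $\End(H_1(A)^{\otimes m})$ specialises to a single element of $\Lambda_m$, simultaneously in the prime to $p$ \'etale realisations and the crystalline realisation.
\end{enumerate}
\end{thm}

\subsubsection{}\label{lattice}
If $v$ is finite, we apply this to the reduction of $A_x$. If $v$ is archimedean we put $\Lambda_m=\End(H_1(A_x(\C),\Q)^{\otimes m})$. Let $\Lambda=\bigoplus_{m\leq m_0}\Lambda_m$, with $m_0$ large enough that $G$ and the generic Mumford--Tate groups of the components of $Y$ are cut out by tensors of these degrees. The trace form is nondegenerate, so $\Lambda\otimes C_v$ embeds in $\bigoplus\End(H_x^{\otimes m})$. Fix a $\Q$-basis of $\Lambda$. The \emph{height} of a rational vector is the largest of the common denominator and the absolute values of the numerators of its coordinates.

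There is a basis of $H_x$ in which all elements of $\Lambda$ have algebraic coordinates. At an archimedean place we use a Betti basis. At a finite place, the numerical motives generated by $\bar A_x$ form a Tannakian category \cite{jan}. It has a fibre functor over $\Qbar$, which becomes isomorphic to the crystalline one over $C_v$ \cite{del-tann}. In such a basis the flag variety $Gr_\mu$ of $G$, which contains the periods of the points of $B$ as an open subset, is defined over $\Qbar$.

We shall also use the subspace and the group
$$\fri=\{w\in\Lambda_1:w^\dagger=-w\},\qquad I=\{\gamma\in\Lambda_1:\gamma\gamma^\dagger=1\}.$$
For $x'\in B$ and $t\in\Lambda$, write $\phi_{x'}(t)$ for the class of $t$ modulo the subspace $\Fil^0$ defined by the period of $x'$. This is $\Q$-linear in $t$. For $w\in\fri$ it is the tangent vector $w\cdot z'$.

\begin{lem}\label{tensor}
After shrinking $B$, there is $c>0$ with the following property. To each translate $y$ of level at most $M\geq2$ with $0<d_v(y,Y)\leq c$ we can attach $t_y\in\Lambda$, of height $M^{O(1)}$, such that
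\begin{enumerate}
\item $\|\phi_x(t_y)\|$ and $d_v(y,Y)$ have ratio bounded above and below;
\item if $x'\in B$ and $\phi_{x'}(t_y)=0$, then the companion $y'$ lies in $Y$.
\end{enumerate}
\end{lem}
\begin{proof}
Each component of $Y$ is the image of an unramified map from a smooth projective Shimura variety $Y_1$. On $Y_1$ there is an integral horizontal Hodge tensor $t$ whose stabiliser is the generic Mumford--Tate group. The Kodaira--Spencer action $u\mapsto u\cdot t$, from the tangent bundle of $\cA$ to $\gr^{-1}$ of the tensor bundle, has kernel exactly the tangent bundle of $Y_1$. It therefore embeds the normal bundle as a subbundle. By (\ref{charts}) and the projectivity of $Y_1$, the following holds uniformly near each local branch of $Y$: the norm modulo $\Fil^0$ of the parallel transport of $t$ is comparable to the distance from that branch.

Choose an algebraic point $y_1\in Y$ with $d_v(y,y_1)\leq2d_v(y,Y)$. Transport $t$ from $y_1$ to $y$, and let $t_y$ be its pullback by $\iota_y$. Then (1) and (2) hold, and $t_y$ has bounded norm on $H_x$.

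If $v$ is archimedean, $t_y$ is a Betti tensor with denominator dividing a fixed power of the level, which gives the height bound. If $v\mid p$, then $A_y$ and $A_{y_1}$ have the same reduction, so $t_y\in\Lambda$ by (\ref{cycles}(3)). The elements of $\Lambda$ which are integral in every prime to $p$ realisation, and whose norm on $H_x$ is at most a given bound, form a lattice. Indeed the trace form takes values in $p^{-j}\Z$ on them, for some fixed $j$. A fixed power of the level multiplies $t_y$ into this lattice. Finally $\Tr(t_yt_y^\dagger)=\Tr(tt^\dagger)$ takes only finitely many values, so (\ref{cycles}(2)) bounds $t_y$ in $\Lambda\otimes\R$.
\end{proof}

\subsection{Corrections}

\subsubsection{}
Fix an exponent $A\geq1$. The \emph{relations of scale $M$} are the tensors $t_y$ of (\ref{tensor}) attached to translates of level at most $M$, together with the elements of $\fri$ of height at most $M^A$.

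For $\theta>0$, we say that $x'\in B$ is a \emph{$\theta$-correction at scale $M$} if every relation $t$ of scale $M$ with $\|\phi_x(t)\|\leq e^{-\theta}$ satisfies $\phi_{x'}(t)=0$.

The following is immediate from (\ref{tensor}).

\begin{lem}\label{near special}
There is $C$ such that if $\theta\geq1$ and $x'$ is a $\theta$-correction at scale $M$, then every translate $y\notin Y$ of level at most $M$ with $\lambda_v(y,Y)\geq C\theta$ has its companion in $Y$.
\end{lem}

We need corrections for two very different values of $\theta$.

\begin{lem}\label{log correction}
There is $\Theta\geq1$ such that for every $M\geq2$ there is a $(\Theta\log M)$-correction at scale $M$.
\end{lem}
\begin{proof}
Suppose not, and choose $M_j\geq2$ admitting no $(j\log M_j)$-correction. The relations $t$ of scale $M_j$ with $\|\phi_x(t)\|\leq M_j^{-j}$ span a subspace of $\Lambda$, and we choose a basis from among them. In a fixed affine chart of $Gr_\mu$ containing $z$, the condition that this basis lie in $\Fil^0$ is a system $E_j$ of boundedly many polynomial equations of bounded degree. By (\ref{lattice}) the coefficients lie in a fixed number field and have height $M_j^{O(1)}$.

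In an ultrapower of $C_v$, let $\cO$ be the ring of sequences of size $M_j^{O(1)}$. It is a valuation ring of an algebraically closed field. Its maximal ideal $\fm$ consists of the sequences smaller than every fixed power of $1/M_j$. The sequences of height $M_j^{O(1)}$ in our number field form a subfield $k_0\subset\cO$, over which $(E_j)$ is defined, and $z$ solves $(E_j)$ modulo $\fm$.

A maximal subfield of $\cO$ containing $k_0$ maps isomorphically onto $\cO/\fm$. Lifting $z$ to it gives an exact solution congruent to $z$ modulo $\fm$. For almost all $j$ this is the period of a point of $B$, and that point is a correction.
\end{proof}

\begin{lem}\label{liouville}
There is $A'$ such that every relation $t$ of scale $M\geq2$ has height at most $M^{A'}$, and either $\phi_x(t)=0$ or $\|\phi_x(t)\|\geq\exp(-M^{A'})$.
\end{lem}
\begin{proof}
Consider a point of $\cA$ related to $x$ by a polarised quasi-isogeny with denominator $M^{O(1)}$. It is algebraic of degree $M^{O(1)}$, and by \cite{fal} its logarithmic Weil height is $O(\log M)$. By Liouville's inequality its distance from a fixed closed subvariety over $\Qbar$ is either zero or at least $\exp(-M^{O(1)})$. For $t=t_y$ we apply this to $y$ and $Y$.

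For $t=w\in\fri$, we may multiply $w$ by a rational number of height $M^{O(1)}$ to make it small in $\fri\otimes k$. The Cayley transform $\cay(w)=(1+w)(1-w)^{-1}$ is then an element of $I$ close to $1$, and the distance from $z$ to $\cay(w)z$ is comparable to $\|w\cdot z\|$. The point of $B(x)$ with period $\cay(w)z$ is related to $x$ by the quasi-isogeny $\cay(w)$. At a finite place this quasi-isogeny is prime to $p$, and it lifts by Grothendieck--Messing theory. Apply Liouville's inequality to this point and $\{x\}$.
\end{proof}

\begin{lem}\label{good scales}
Let $\epsilon_0>0$ and let $S$ be a finite set of places. There are arbitrarily large $M$ such that $x$ itself is an $M^{\epsilon_0}$-correction at scale $M$ for every $v\in S$.
\end{lem}
\begin{proof}
Call $M$ \emph{bad} for $v$ if some relation of scale $M$ satisfies $0<\|\phi_x(t)\|\leq\exp(-M^{\epsilon_0})$. Choose an integer $b$ with $2^b\epsilon_0>2A'$. Fix $J$, and put $M_j=M^{2^j}$ for $0\leq j\leq J$. We claim that if $M$ is large then at most $b\dim\Lambda$ of the $M_j$ are bad. This bound is independent of $J$, so the lemma follows on taking $J$ larger than the sum of the bounds for $v\in S$.

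If the claim fails, there are $\dim\Lambda+1$ bad indices which are congruent modulo $b$, and the corresponding relations are linearly dependent. So one of them, say $t$ of index $j$, is a combination of relations of index at least $j+b$. By Cramer's rule we may take the coefficients to have height $M^{O_J(1)}$. Then
$$0<\|\phi_x(t)\|\leq M^{O_J(1)}\exp(-M_j^{2A'}),$$
which contradicts (\ref{liouville}) for large $M$.
\end{proof}

\section{Homogeneous places}

For a finite place $v\mid p$, the prime to $p$ part of $\rho$ is unramified at $v$, and we write $\varphi_v=(\varphi_{v,q})_{q\neq p}$ for the image of Frobenius. We call $v$ \emph{homogeneous} if it is archimedean or if a power of $\varphi_v$ is central. In this section $v$ is homogeneous.

\subsection{Parametrising the translates}

\subsubsection{}\label{parameters}
All translates lie in a compact subset of $X(C_v)$. This is clear if $v$ is archimedean. If $\varphi_v^e$ is central, they are all defined over the unramified extension of $L_v$ of degree $e$.

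If $y$ and $y_0$ are nearby translates, let $\gamma(y,y_0)$ be the composite of $\iota_y$, parallel transport from $y$ to $y_0$, and $\iota_{y_0}^{-1}$. It is an element of $I$ and is bounded in $\Lambda_1\otimes k$. Identifying $H_{y_0}$ with $H_x$, the period of $y$ in the chart at $y_0$ is $\gamma(y,y_0)z$. We have
$$\gamma(y,y_1)=\gamma(y_1,y_0)^{-1}\gamma(y,y_0).$$
By compactness there is thus a finite set of translates $y_0$ such that every translate $y$ satisfies $\gamma(y,y_0)=\cay(u)$ for one of them, with $u\in\fri$ lying in a small box about $0$ in $\fri\otimes k=k^n$.

If $y$ has level at most $M$, then $\gamma(y,y_0)$ has denominator $O(M)$. It is also bounded in $\Lambda_1\otimes\R$, by positivity of the Rosati involution when $v$ is finite. Hence $u$ has height $M^{O(1)}$.

We fix $y_0$, and write $\psi(u)\in B(y_0)$ for the point with period $\cay(u)z$. We may assume that $\psi$ is analytic on a larger box and maps it into a bounded subset of an affine open $\cA_0\subset\cA$. Let $f_1,\dots,f_m$ generate the ideal of $Z\cap\cA_0$.

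\subsection{A quantitative Ax--Lindemann theorem}

\subsubsection{}\label{weakly special}
The Ax--Lindemann theorem \cite{pt} says that a curve germ in $Z$ whose periods lie on an algebraic curve is contained in a weakly special subvariety of $Z$. Let $Z^{ws}$ be the Zariski closure of the union of the weakly special subvarieties of $Z$ of positive dimension. By a theorem of Ullmo \cite{ull}, a Hodge generic irreducible subvariety in which these are dense is, up to finite covers, the product of a nontrivial factor of the ambient Shimura variety with a subvariety of the complementary factor. As $G^{ad}$ is $\Q$-simple and $Z\neq X$, every component of $Z^{ws}$ lies in a proper special subvariety. We assume in this section that $Y\supset Z^{ws}$.

\subsubsection{}
For a tuple $P=(P_1,\dots,P_{n-1})$ of polynomials on $\fri$, let $\xi_P$ be the vector field sending a function $f$ to the Jacobian determinant of $(P_1,\dots,P_{n-1},f)$. Its nonconstant trajectories lie on algebraic curves. We write $\|P\|$ for the largest absolute value of a coefficient.

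\begin{lem}\label{ax}
For each $d$ there are $\kappa$ and $C$ such that for all $P$ of degree at most $d$ and all $u$ in the box with $\psi(u)\in X$,
$$\Big(e^{-\lambda_v(\psi(u),Y)}\,\|d\psi_u(\xi_P)\|\Big)^{C}\leq C(1+\|P\|)^C\max_{i,\ j\leq\kappa}|\xi_P^j(f_i\circ\psi)(u)|.$$
\end{lem}
\begin{proof}
Let $\cP\to\cA_0$ be the standard principal bundle, whose points are the symplectic isomorphisms from $H_x$ to the de Rham homology. It is an affine variety over $C_v$. It has an algebraic period map to the Lagrangian Grassmannian, which is \'etale on the horizontal leaves. So each $w\in\mathfrak{sp}(H_x)$ defines an algebraic horizontal vector field $w^\natural$ on $\cP$, lifting the action of $w$ on the Grassmannian.

Consider the affine variety of triples $(P,u,b)$ with $\det(1-u^2)\neq0$ and $b\in\cP$. On it define the vector field
$$\xi^\natural=\big(0,\ \xi_P,\ (\xi_P(\cay)\cay^{-1})^\natural\big).$$
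If $b(u)$ is the horizontal frame over $\psi(u)$ given by our chart, then $\xi_P^j(f_i\circ\psi)(u)$ is the value of $(\xi^\natural)^jf_i$ at $(P,u,b(u))$.

The ideal generated by all the $(\xi^\natural)^jf_i$ is generated by those with $j\leq\kappa$, for some $\kappa$. At a zero of this ideal, the trajectory of $\xi^\natural$ projects into $Z$. Its periods are obtained by applying $\cay(u(t))$ to a fixed point, so they lie on an algebraic curve. Identifying $C_v$ with $\C$, we conclude from (\ref{weakly special}) that either the projected trajectory has initial velocity zero or $b$ lies over $Y$.

By the Nullstellensatz, a power of the product of any equation of $Y$ with any component of this velocity lies in the ideal. Evaluating these finitely many identities at $(P,u,b(u))$ gives the inequality.
\end{proof}

\subsection{Counting}

We use subanalytic sets in the sense of the structure $\R_{an}$ or its $p$-adic analogue. The next lemma is the determinant method of \cite{bp}, applied as in \cite{hab-app} to points near a set.

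\begin{lem}\label{determinant}
Let $(W_t)$ be a subanalytic family of subsets of a bounded box in $k^e$, each of dimension less than $e$, and let $\epsilon>0$. There are $d=d(e,\epsilon)$ and $C$ such that for all $t$ and all large $H$, the points of $\Q^e$ of height at most $H$ within distance $H^{-C}$ of $W_t$ lie on at most $CH^\epsilon$ hypersurfaces of degree at most $d$.
\end{lem}
\begin{proof}
If $e=1$ the sets $W_t$ have bounded cardinality, and the claim is clear. Suppose $e>1$. We use the uniform parametrisation theorems of \cite{pw} and \cite{ccl}. For any prescribed order, they cover $W_t$ by boundedly many maps from subsets of the unit box in $k^{e-1}$, each admitting uniformly bounded Taylor approximations of that order.

Let $D\asymp d^e$ be the number of monomials of degree at most $d$. Evaluate them at $D$ points within $H^{-C}$ of the image of one ball of radius $s$. Taylor expansion bounds the resulting determinant by $O(s^\beta+H^{-C})$, where $\beta\asymp D^{e/(e-1)}$. If the points are rational of height at most $H$, the determinant is either zero or $\gg H^{-dD}$ in absolute value.

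Since $\beta/(dD)\to\infty$ with $d$, it must vanish when $s=H^{-\epsilon/(e-1)}$ and $d$ and $C$ are large. The rational points near the image of one ball therefore lie on one hypersurface, and there are $O(H^\epsilon)$ balls.
\end{proof}

\begin{prop}\label{counting}
Let $\epsilon_0>0$. There are $A$ and $C$ with the following property. Let $M$ be large, $\theta\geq\log M$, and $x'$ a $\theta$-correction at scale $M$. Then there is a set $\Xi\subset X(C_v)$ of at most $M^{\epsilon_0}$ points such that every translate $y\notin Y$ of level at most $M$ with $\lambda_v(y,Z)\geq C\theta$ has its companion in $Y\cup\Xi$.
\end{prop}
\begin{proof}
It suffices to treat one chart from (\ref{parameters}). Let $\cU\subset\fri$ be the set of parameters of those translates in the statement whose companion is not in $Y$. The companion of $\psi(u)$ has period $\psi'(u)=\cay(u)z'$. So it suffices to cover $\cU$ by $O(M^{\epsilon_0/2})$ varieties on each of which the rational map $\psi'$ is constant.

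Call an irreducible $\Q$-subvariety of $\fri$ \emph{controlled} if its ideal is generated by polynomials of degree $O(1)$ and height $M^{O(1)}$. The components of the intersection of a controlled variety with a hypersurface of degree $O(1)$ and height $M^{O(1)}$ are controlled. Starting from $\fri$ and descending on the dimension, we need only prove the following claim.

\smallskip
\emph{If $U$ is controlled of dimension $e\geq1$ and $\psi'$ is not constant on $U$, then $\cU\cap U$ lies on $O(M^{\epsilon_0/2n})$ hypersurfaces of bounded degree not containing $U$.}
\smallskip

The hypersurfaces may have coefficients in $C_v$. Indeed the polynomials of bounded degree vanishing on any subset of $\cU$ have a basis over $\Q$ of height $M^{O(1)}$, so we can always replace them by rational ones of small height. In particular one hypersurface disposes of the singular points of $U$ and of the points where $\psi'|_U$ has zero differential. If $U$ is not geometrically irreducible, all its rational points are singular and we are done.

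Let $u\in\cU\cap U$ be any other point. Choose $n-e$ of the generators of the ideal of $U$ with independent differentials at $u$. Complete them by $e-1$ coordinate functions to a tuple $P$ such that $d\psi'_u(\xi_P)\neq0$. The field $\xi=\xi_P$ is tangent to $U$, and there are boundedly many possibilities for it.

The element $w=\cay(u)^{-1}\xi(\cay)(u)$ lies in $\fri$ and has height $M^{O(1)}$. We choose $A$ so that it is a relation of scale $M$. As $w\cdot z'\neq0$ and $x'$ is a correction, we have $\|w\cdot z\|>e^{-\theta}$, and so $\|d\psi_u(\xi)\|\gg e^{-\theta}$. Also $\lambda_v(\psi(u),Y)=O(\theta)$ by (\ref{near special}). Hence (\ref{ax}) gives
$$|\xi^jf(u)|\geq e^{-C_1\theta}$$
for some $j\leq\kappa$ and some $f$, with $C_1$ independent of $C$. Here we may take $f$ to be a $k$-valued coordinate of one of the $f_i\circ\psi$, which have values in a fixed finite extension of $k$.

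On the other hand $|f(u)|\leq\eta$ for some $\eta\asymp e^{-C\theta}$. If $C$ is large, there is therefore a least $j\leq\kappa$ with $|\xi^jf(u)|>\eta^{3^{-j}}$, and $j\geq1$. Put $\sigma=\eta^{3^{-j}}$ and $F=\xi^{j-1}f$, so that
$$|F(u)|\leq\sigma^3,\qquad|\xi F(u)|>\sigma.$$
Since $\theta\geq\log M$, increasing $C$ makes $\sigma$ smaller than any prescribed power of $1/M$. The flow of $\xi$ exists for time $M^{-O(1)}$, and along it the second derivative of $F$ is bounded by $M^{O(1)}$. Newton's method along this flow produces a point of
$$W=\{u_1\in U(k)\text{ in the larger box}:F(u_1)=0,\ \xi F(u_1)\neq0\}$$
within distance $\sigma$ of $u$.

The set $W$ has dimension less than $e$, since $\xi$ is tangent to $U$. It belongs to a fixed subanalytic family, parametrised by the coefficients of $P$ and of the equations of $U$. Project to $e$ coordinates which are algebraically independent on $U$, and apply (\ref{determinant}). This proves the claim.

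There is no circularity in the choice of constants. The degrees in (\ref{determinant}) do not depend on the family, so the degrees and heights of all the controlled varieties are bounded in advance. These bounds determine $A$ and $\kappa$, and $C$ is chosen last.
\end{proof}

\section{The remaining places}

In this section $v\mid p$ is a finite place which is not homogeneous. We write $\fg$ for the Lie algebra of $G^{der}$.

\subsection{An auxiliary prime}

For $r\neq p$, let $u_r\in\fg(\Q_r)$ be the projection of the logarithm of $\varphi_{v,r}$ along the centre.

\begin{lem}\label{elliptic prime}
Suppose $G^{ad}$ is of type $A_1$, $B_n$, $C_n$ or $D_{2n}$. There are infinitely many split primes $r$ such that
$$\inf_{g\in K_rt_r^mK_r}\|\Ad(g^{-1})u_r\|\longrightarrow\infty\qquad\text{as }m\to\infty.$$
\end{lem}
\begin{proof}
The projector from $\End(V)$ onto $\fg$ is a Hodge class. By (\ref{cycles}), the characteristic polynomial of $\varphi_{v,r}$ on $\fg(\Q_r)$ therefore has rational coefficients independent of $r$. Frobenius is semisimple and no power of it is central, so some root $\alpha$ is not a root of unity. Being a quotient of two Weil numbers of the same weight, $\alpha$ lies in a Galois CM field and satisfies $\bar\alpha=\alpha^{-1}$.

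The group $G^{ad}_\R$ is an inner form of a compact group. So complex conjugation acts on the Dynkin diagram by the opposition involution, which is trivial for the types listed. Hence the field $F_0$ cut out by the Galois action on the diagram is totally real.

Let $r$ be a large prime whose Frobenius in the Galois closure of $F_0(\alpha)$ is complex conjugation. Then $r$ is split. Moreover the $r$-adic logarithm of $\alpha$ is nonzero and is negated by this Frobenius. Thus $\ad u_r$ has an eigenvalue outside $\Q_r$, and $u_r$ lies in no Borel subalgebra defined over $\Q_r$.

Suppose $\Ad(t_r^{-m}k_m^{-1})u_r$ were bounded along a sequence $m\to\infty$, with $k_m\in K_r$. We may assume that $k_m$ converges to some $k_\infty$. Then $\Ad(k_\infty^{-1})u_r$ has no component in the root spaces expanded by $t_r^{-1}$. As $t_r$ is regular, this puts it in a Borel subalgebra, a contradiction.
\end{proof}

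\subsection{Unipotent Hecke orbits}

\subsubsection{}
Let $r$ be a split prime and $X_\infty\to X_{\Qbar}$ the $K_r$-torsor obtained by passing to infinite level at $r$. The group $G^{sc}(\Q_r)$ acts on $X_\infty$ and preserves each connected component. Let $\cN$ be the compact set of nilpotent elements of $\fg(\Q_r)$ of norm one, for a $K_r$-invariant norm. For $j\geq0$ and $\nu\in\cN$ put
$$\Omega_j(\nu)=\{\exp(t\nu)K_r:t\in r^{-j}\Z_r\}.$$
This is a finite set of cosets, and it is locally constant in $\nu$.

Let $Z_j\subset X$ be the image of the set of $\tilde y\in X_\infty$ such that $\tilde y\,\Omega_j(\nu)\subset Z$ for some $\nu$. Only finitely many sets $\Omega_j(\nu)$ occur, so $Z_j$ is closed. The $Z_j$ decrease, and we fix $j$ such that $Z_j=Z'$ is their intersection.

\begin{lem}\label{unipotent}
The subvariety $Z'$ is contained in a finite union $Y_r$ of proper special subvarieties.
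\end{lem}
\begin{proof}
By compactness of $\cN$, for each $\tilde y$ over $Z'(\C)$ there is $\nu\in\cN$ such that the orbit $\tilde y\exp(\Q_r\nu)$ maps into $Z$. This orbit then maps into $Z'$.

Suppose some component of $Z'$ is Hodge generic. Choose such a component $W$ of largest dimension, a complex point $y\in W$ which is generic over $\Qbar$, and $\tilde y$, $\nu$ as above. Hecke operators preserve both transcendence degree and Hodge genericity. So every point of the orbit lies over a generic point of a Hodge generic component of $Z'$ of dimension $\dim W$.

Suppose first that $\dim W=0$. Then the orbit has finite image in $X$, so $\tilde y\exp(t\nu)$ and $\tilde y\exp(t'\nu)$ have the same image for pairs with $|t-t'|$ arbitrarily large. An element of $G(\Q)$ fixing a Hodge generic point of $\fX$ is central. Hence $\exp((t-t')\nu)$ lies in $K_r$ modulo the centre, which is absurd.

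Now suppose that $\dim W>0$. The connected algebraic monodromy group of a Hodge generic subvariety of positive dimension is a nontrivial normal $\Q$-subgroup of $G^{der}$ \cite{and}, hence equals $G^{der}$. So the $r$-adic closure of the monodromy is open in $G^{der}(\Q_r)$. It follows that the preimage of such a subvariety in a connected component of $X_\infty$ has finitely many irreducible components, each with open stabiliser in $G^{sc}(\Q_r)$.

Let $\tilde W$ be the Zariski closure of $\tilde y$ over $\Qbar$. We have shown that its orbit under $\exp(\Q_r\nu)$ is finite. This group is divisible, so it stabilises $\tilde W$. Taking commutators with small elements, we see that the stabiliser meets some simple factor of $G^{sc}(\Q_r)$ in an open unbounded subgroup. By a theorem of Tits \cite{pra} it contains that factor. By strong approximation the orbits of the factor have dense image in $X(\C)$. Thus $W=X$, contradicting $W\subset Z$.
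\end{proof}

\subsection{A Tate--Voloch inequality}

\begin{prop}\label{voloch}
Let $r\neq p$ be as in (\ref{elliptic prime}), and let $Y\supset Y_r$. There is a constant $C$, and for each $b\geq1$ there is $m_b$, with the following property. Suppose $g\in\cG$ satisfies
\begin{enumerate}
\item $g_p\in K_p$, and $g_r\in K_rt_r^mK_r$ with $m\geq m_b$;
\item $r^b$ does not divide the order of $GL(V_\Z/qV_\Z)$ for any prime $q\neq r$ with $g_q\notin K_q$.
\end{enumerate}
Then
$$\lambda_v(xg,Z)\leq C\lambda_v(xg,Y)+C.$$
\end{prop}
\begin{proof}
Put $y=xg$, and let $\tilde y$ be the image of $\tilde xg$ in $X_\infty$. For $\nu\in\cN$, the pullbacks of $Z$ by the elements of $\Omega_j(\nu)$ are defined on a fixed finite cover of $X$, and their intersection lies over $Z'\subset Y$. Since only finitely many sets $\Omega_j(\nu)$ occur, there is $C$ with
$$\min_{\omega\in\Omega_j(\nu)}\lambda_v(\tilde y\omega,Z)\leq C\lambda_v(y,Y)+C$$
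for all $\nu$ and $\tilde y$. The function $\lambda_v(\cdot,Z)$ is Galois invariant. So it suffices to find $\nu$ such that every point of $\tilde y\,\Omega_j(\nu)$ is conjugate to $y$ over $L_v$.

Take $e\in r^c\Z_r\subset\hat\Z$, with $c$ large in terms of $b$, and let $\sigma\in\Gal(\bar L_v/L_v)$ induce the $e$-th power of Frobenius. Then
$$\sigma(\tilde xg)=\tilde xg\cdot g^{-1}\rho(\sigma)g.$$
At a prime $q$ with $g_q\in K_q$, the last factor lies in $K_q$. At the primes in (2), the element $\varphi_{v,q}^e$ is the $r^c$-th power of an element of a pro-$r$ subgroup of $GL(V_{\Z_q})$, so it is trivial. At $r$, we can write $\varphi_{v,r}^e$ as $\exp(eu_r)$ times a central element of $K_r$. Therefore $\sigma(y)$ is the image of $\tilde y\exp(eu')$, where $u'=\Ad(g_r^{-1})u_r$.

By (\ref{elliptic prime}), $\|u'\|$ tends to infinity with $m$, uniformly in $g$. So for large $m$ we can choose $e_0\in r^c\Z_r$ with $\|e_0u'\|=r^j$, and $e_0$ tends to zero with $1/m$. The element $e_0u'$ is conjugate to $e_0u_r$, so its characteristic polynomial on $V$ tends to that of a nilpotent element. By compactness its distance from $r^{-j}\cN$ tends to zero, and we choose $\nu\in\cN$ with $r^{-j}\nu$ nearest to it.

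By the Cayley--Hamilton theorem, the difference between $\exp(te_0u')$ and $\exp(tr^{-j}\nu)$ tends to zero uniformly for $t\in\Z_r$. For large $m$ these elements thus define the same coset of $K_r$, and $\nu$ is as required.
\end{proof}

\section{Proof of the main theorem}

We now prove (\ref{local}). We first check that different Hecke operators have few points in common, even when $A_x$ has extra endomorphisms.

\subsection{Distinct operators}

\begin{lem}\label{disjoint}
Fix a product $a$ of powers of the $t_q$. There is a finite set $\Xi_0\subset X(\Qbar)$ containing $T_{at_\ell}x\cap T_{at_{\ell'}}x$ for all distinct split primes $\ell,\ell'$ not occurring in $a$.
\end{lem}
\begin{proof}
Write $\tilde x=[z_0,g_0]$ in the complex uniformisation. Let $J\subset G$ be the centraliser of the Mumford--Tate group of $z_0$, so that $J(\Q)$ is the stabiliser of $z_0$ in $G(\Q)$.

If $xg=xg'$ with $g\in Kat_\ell K$ and $g'\in Kat_{\ell'}K$, then $g_0gK=\gamma g_0g'K$ for some $\gamma\in J(\Q)$. Since $g'_\ell\in K_\ell$, the component at $\ell$ shows that $g_0g\in J(\Q_\ell)g_0KaK$. So $xg$ lies in the image of
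$$J(\Q)\backslash J(\Af)g_0KaK/K,$$
which is finite by the finiteness of class numbers.
\end{proof}

\subsection{Conclusion}

\subsubsection{}
We make our choices in the following order.

For each $v\in S$ which is not homogeneous, choose a prime $r_v$ as in (\ref{elliptic prime}). We take these distinct from one another and from the residue characteristics of $S$. Let $R$ be the set of these primes, with one further split prime away from $S$ added if it would be empty. Let $Y$ be a Galois stable finite union of proper special subvarieties containing $Z^{ws}$ and the $Y_r$ for $r\in R$.

Put $\beta=1/(2c_0)$ and $\epsilon_0=\beta\delta/4$. Choose $A$ by (\ref{counting}) at the homogeneous places of $S$, and then $\Theta$ by (\ref{log correction}) at all places of $S$.

By Dirichlet's theorem, the density of the primes $q$ such that $r^b$ divides the order of $GL(V_\Z/qV_\Z)$ tends to zero as $b\to\infty$. So we may fix $b$ and a set $\Pi$ of split primes of positive density, away from $R$ and $S$, such that condition (2) of (\ref{voloch}) holds for all $r\in R$ and all $q\in\Pi\cup R$ other than $r$.

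Finally put $a=\prod_{r\in R}t_r^m$, with $m$ large enough for (\ref{voloch}). Let $\eta$ be the bound for the proportion in (\ref{bounded}) when $g=a$. It tends to zero as $m\to\infty$.

\subsubsection{}\label{combined}
Let $M$ be a large scale given by (\ref{good scales}), and consider the primes $\ell\in\Pi$ with $M^\beta\leq\ell\leq2M^\beta$. The translates in $\Sigma_\ell=T_{at_\ell}x$ have level at most $M$.

We combine (\ref{counting}) at the homogeneous places with (\ref{voloch}) and (\ref{near special}) at the others. This gives a constant $C$, independent of $m$ and $M$, with the following property.

\smallskip
\emph{Let $v\in S$, let $\theta\geq\log M$, and let $x'$ be a $\theta$-correction at scale $M$. There is a set $\Xi$ of at most $M^{\epsilon_0}$ points, independent of $\ell$, such that every $y\in\Sigma_\ell\setminus Y$ with $\lambda_v(y,Z)\geq C\theta$ has its companion in $Y\cup\Xi$.}

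\subsubsection{}
We apply (\ref{combined}) twice. First take $\theta=M^{\epsilon_0}$ and $x'=x$, so that each translate is its own companion. Then there are at most $|S|M^{\epsilon_0}$ points outside $Y\cup Z$, in all the $\Sigma_\ell$ together, with $\lambda_v(y,Z)\geq CM^{\epsilon_0}$ for some $v\in S$. For large $M$ none of them lies in the fixed finite set $\Xi_0$. So by (\ref{disjoint}) each belongs to only one $\Sigma_\ell$.

There are $\gg M^\beta/\log M$ primes $\ell$ available, and $\epsilon_0<\beta$. We may therefore choose $\ell$ so that
$$\lambda_v(y,Z)<CM^{\epsilon_0}\qquad\text{for all }v\in S\text{ and }y\in\Sigma_\ell\setminus(Y\cup Z).$$

Next take $\theta=\Theta\log M$, with $x'$ given by (\ref{log correction}). The companions of the elements of $\Sigma_\ell$ make up $T_{at_\ell}x'$. Apply (\ref{exact}) at $x'$, to $Y$ and to each point of $\Xi$. We find that the proportion of $\Sigma_\ell$ lying outside $Y$ with $\lambda_v(y,Z)\geq C\Theta\log M$ is
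$$O(M^{\epsilon_0}\ell^{-\delta})=O(M^{-3\epsilon_0}).$$

Lastly $\Sigma_\ell=T_a(T_{t_\ell}x)$, so by (\ref{bounded}) the proportion of $\Sigma_\ell$ with $\lambda_v(y,Z)>R_a$ is at most $\eta$.

\subsubsection{}
Adding the three ranges, we obtain for each $v\in S$
$$\frac1{\deg(at_\ell)}\sum_{y\in\Sigma_\ell,\ y\notin Y\cup Z}\lambda_v(y,Z)\leq R_a+\eta\,C\Theta\log M+O(M^{-2\epsilon_0}).$$
Here $\log M\leq\beta^{-1}\log\ell$, and $C$, $\Theta$ and $\beta$ do not depend on $m$. Given $\epsilon>0$, we choose $m$ so that $\eta C\Theta\beta^{-1}<\epsilon/2$, and then let $M$ tend to infinity through the scales of (\ref{good scales}). The right hand side is eventually at most $\epsilon\log\ell$. This proves (\ref{local}), and with it the theorems of the introduction. \qed

\end{document}
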